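\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage{hyperref}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\DoF}{DoF}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Interference alignment with finite diversity and ranks of Hadamard products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a wireless network in which every link is a generic diagonal $L\times L$ matrix. Cadambe-Jafar show that, as $L\to\infty$, linear schemes for $K$ users approach $K/2$ degrees of freedom; their scheme needs $L$ to be exponential in $K^2$. Li-\"Ozg\"ur and Sun-Luo ask what can be achieved when $L$ is smaller. We prove that the largest number of degrees of freedom of a linear scheme, over all numbers of users, is $(\log L)^{\Theta(1)}$, both for interference channels and for X networks. The upper bound is obtained by degenerating to a special channel, built from a polylogarithmic number of Hadamard multipliers which together detect the rank of every block matrix.
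\end{abstract}

\maketitle

\section{Introduction}

Let $H=(H_{ij})$ be a $K\times K$ array of generic diagonal $L\times L$ matrices. We regard $H_{ij}$ as the channel from transmitter $j$ to receiver $i$ over $L$ time or frequency slots; the integer $L$ is called the \emph{diversity}. Let $\DoF(K,L)$ be the largest number of data streams per slot that can be carried without interference by linear precoding and decoding, when transmitter $i$ sends only to receiver $i$. Let $\DoF_X(K,L)$ be the same quantity for the \emph{X network}, in which any transmitter may send to any receiver. (Precise definitions are given in \S\ref{sec:schemes}.) Time sharing achieves the value 1, and Cadambe-Jafar discovered that one can do far better.

\begin{thm}\cite{cj}\label{cj_thm}
For $K\ge2$, we have $\sup_L\DoF(K,L)=K/2$.
\end{thm}

Their scheme, even in its more economical form \cite{ot}, needs $L$ to be exponential in $K^2$ in order to reach a fixed fraction of $K/2$. For a given $L$, it yields on the order of $\sqrt{\log L}$ degrees of freedom. Li-\"Ozg\"ur \cite[\S I]{lo} ask whether an exponential diversity requirement is inherent in all linear schemes, and Sun-Luo \cite[\S 1.2]{sl} ask how many degrees of freedom are possible when $L$ is polynomial in $K$.

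The case $K=3$ was solved by Bresler-Tse \cite{bt}. For $K\ge4$ users sending equally many streams, Li-\"Ozg\"ur \cite[Theorem 3]{lo} prove the upper bound
\begin{equation*}
\frac K2\left(1-2^{-17}\min\left\{L^{-1/4},\,2^{(K-2)(K-3)/4}L^{-1/2}\right\}\right),
\end{equation*}
which is still linear in $K$. Sun-Luo \cite{sl} prove the bound 2 when each user sends a single stream. These results leave open the possibility that many users, each sending many streams, can together achieve a positive power of $L$. We show that they cannot: the true order of growth is polylogarithmic.

To state the inequality behind this, let $U_1,\ldots,U_K$ and $V_1,\ldots,V_K$ be subspaces of $\bC^L$. Let $Z_{ij}$ be the restriction of the bilinear form $u^TH_{ij}v$ to $U_i\times V_j$, and let $Z=(Z_{ij})$ be the resulting bilinear form on $\bigoplus U_i\times\bigoplus V_j$. Our results are the following.

\begin{thm}\label{main}
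There are absolute constants $c,C>0$ such that the following hold for all $L\ge2$.
\begin{enumerate}
\item (Theorem \ref{rank_inequality}) For any $K$, for generic $H$, and for all subspaces $U_i,V_j\subset\bC^L$, we have
\begin{equation*}
(\rk Z)^2\le C(\log KL)^{C}\cdot L\cdot\sum_{i,j}\rk Z_{ij}.
\end{equation*}
\item (Proposition \ref{lower_bound}, Corollary \ref{upper_bound}) We have
\begin{equation*}
c\sqrt{\log L}\le\sup_K\DoF(K,L)\le\sup_K\DoF_X(K,L)\le C(\log L)^C.
\end{equation*}
\end{enumerate}
\end{thm}

Thus, $d$ degrees of freedom require diversity $\exp(d^{\Omega(1)})$, however many users take part, and diversity polynomial in $K$ gives only $(\log K)^{O(1)}$ degrees of freedom. The lower bound in (2) is the known one \cite{cj,ot}, and we include its short proof. The new statements are (1) and the upper bound in (2).

The difficulty in (1) is that the subspaces may depend on $H$ in an arbitrary way. We degenerate $H$ to a special channel, rescaling by the diagonal torus so that the limit subspaces remain sufficiently spread out. The special channel is built from the matrices of Theorem \ref{hadamard}. These are $(\log N)^{O(1)}$ matrices of size $N\times N$ whose Hadamard products with any $N\times N$ block matrix, with blocks of any sizes, have large rank on average.

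Several of our tools are borrowed. Bounding a rank by rescaling and then comparing the trace with the Hilbert-Schmidt norm is the method of Barak-Dvir-Wigderson-Yehudayoff \cite{bdwy} and Dvir-Garg-Oliveira-Solymosi \cite{dgos}; the rescalings we use are those of Kempf-Ness \cite{kn} and King \cite{king}. The word \emph{merger} is taken from the theory of randomness extractors \cite{ts}, and the composition in \S\ref{sec:chains} is modelled on block-source extraction \cite{nz}. Passing a curve through the data and counting zeroes of a determinant, as we do in \S\ref{sec:special}, is in the spirit of Dvir-Wigderson \cite{dw} and Guruswami-Kopparty \cite{gk}.

We do not determine the optimal exponent in (2). Our proof gives an exponent less than $10^4$, which we have not tried to reduce, and it would be interesting to know whether the truth is $1/2$. We also do not treat block fading, where the same channel coefficient is repeated over many slots.

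Definitions and standard facts are collected in \S\ref{sec:prelim}, and the lower bound is recalled in \S\ref{sec:cj}. Theorem \ref{hadamard} is proven in \S\ref{sec:mergers}. We carry out the degeneration in \S\ref{sec:degen} and analyze the special channel in \S\ref{sec:special}. The proof of Theorem \ref{main} is completed in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$. Logarithms are natural, and vector spaces are finite-dimensional and complex unless otherwise stated. We identify diagonal matrices with vectors, multiply vectors coordinate by coordinate, and write $\langle u,v\rangle=\sum_pu_pv_p$, without complex conjugation. The norm $\|\cdot\|$ of a matrix is the Hilbert-Schmidt norm.

\subsection{Linear schemes}\label{sec:schemes}

A \emph{channel} is an array $H=(H_{ij})_{i,j\in[K]}$ with $H_{ij}\in\bC^L$.

\begin{defn}
A \emph{scheme with $D$ streams} for $H$ consists of a receiver $i(\sigma)\in[K]$, a transmitter $j(\sigma)\in[K]$, and vectors $u_\sigma,v_\sigma\in\bC^L$ for each $\sigma\in[D]$, such that
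\begin{equation}\label{scheme_eq}
\langle u_\sigma,H_{i(\sigma)j(\sigma')}v_{\sigma'}\rangle=
\begin{cases}
1&\text{ if }\sigma=\sigma',\\
0&\text{ if }\sigma\neq\sigma'.
\end{cases}
\end{equation}
We define $\DoF_X(K,L)$ to be the largest value of $D/L$ for which the set of channels admitting a scheme with $D$ streams is Zariski dense. We define $\DoF(K,L)$ in the same way, allowing only schemes with $i(\sigma)=j(\sigma)$ for all $\sigma$.
\end{defn}

Here, $v_\sigma$ is the precoding vector of the stream $\sigma$, and $u_\sigma$ is the filter that recovers it. Different users may send different numbers of streams.

\begin{ex}\cite{js}
Take $K=2$ and $L=3$, with one stream $v_{ij}$ from each transmitter $j$ to each receiver $i$. Choose $v_{11},v_{21}$ generically, and put
\begin{equation*}
v_{12}=H_{22}^{-1}H_{21}v_{11},\qquad v_{22}=H_{12}^{-1}H_{11}v_{21}.
\end{equation*}
At either receiver, the two unwanted streams arrive along a single line, which together with the two wanted streams spans $\bC^3$. The filters therefore exist, and $\DoF_X(2,3)\ge4/3$.
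\end{ex}

\begin{rem}
The set of channels admitting a scheme with $D$ streams is constructible. If it is not Zariski dense, then it has measure zero, as does its set of real points. Our upper bounds therefore hold almost surely whenever the real or complex channel coefficients have a joint density, which is the model of \cite{lo}. They also apply to $\bR$-linear schemes for complex channels \cite{cjw}, with $2L$ in place of $L$, because complexification replaces $H_{ij}$ by $(H_{ij},\overline{H_{ij}})\in\bC^{2L}$.
\end{rem}

\subsection{Block matrices and covers}

An \emph{$n\times m$ block matrix} is a linear map
\begin{equation*}
\Phi=(\Phi_{pj}):V=\bigoplus_{j\in[m]}V_j\to E=\bigoplus_{p\in[n]}E_p.
\end{equation*}
The summands may have any dimensions, including zero. A subspace of $V$ or $E$ is \emph{graded} if it is a direct sum of subspaces of the summands. A vector $f\in\bC^n$ acts on $E$ by scaling $E_p$ by $f(p)$. For $a\in\bC^{n\times m}$, the \emph{Hadamard product} $a\circ\Phi$ is the block matrix with blocks $a(p,j)\Phi_{pj}$. A \emph{minor} of $\Phi$ is an induced block matrix $V'\to E/F$, where $V'$ and $F$ are graded.

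\begin{defn}
A \emph{cover} of $\Phi$ is a pair $(F,V')$ of graded subspaces with $\Phi(V')\subset F$. For $\lambda>0$, we define
\begin{equation*}
\rho_\lambda(\Phi)=\min_{(F,V')}\left(\lambda\dim F+\dim V/V'\right),
\end{equation*}
where the minimum is over all covers. Equivalently, minimizing over graded $F\subset E$,
\begin{equation}\label{rho_formula}
\rho_\lambda(\Phi)=\min_F\Big(\lambda\dim F+\sum_j\rk(V_j\to E/F)\Big).
\end{equation}
\end{defn}

\begin{ex}\label{scalar_example}
Suppose that all summands have dimension 1. By K\H{o}nig's theorem, $\rho_1(\Phi)$ is the size of the largest matching in the support of $\Phi$, which is the rank of $a\circ\Phi$ for $a$ generic with respect to $\Phi$. No single $a$ works for every $\Phi$. Indeed, if the entries of $a$ are non-zero and $\Phi_{pj}=1/a(p,j)$, then $a\circ\Phi$ has rank 1, whereas $\rho_1(\Phi)=\min(n,m)$.
\end{ex}

\begin{lem}\label{basic}
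Let $\Phi$ be an $n\times m$ block matrix.
\begin{enumerate}[(a)]
\item We have $\rk\Phi\le\rho_1(\Phi)\le m\rk\Phi$.
\item If $\Phi':V'\to E/F$ is a minor, then $\rk(a\circ\Phi')\le\rk(a\circ\Phi)$ for all $a$, and
\begin{equation*}
\rho_\lambda(\Phi)\le\rho_\lambda(\Phi')+\lambda\dim F+\dim V/V'.
\end{equation*}
\item The $n\times km$ block matrix $\Phi^{(k)}=[\Phi\ \cdots\ \Phi]$ satisfies $\rho_1(\Phi^{(k)})=k\rho_{1/k}(\Phi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Any cover has $\rk\Phi\le\dim F+\dim V/V'$, and taking $F=0$ in \eqref{rho_formula} gives the rest of (a). For (b), note that $a\circ\Phi'$ is a minor of $a\circ\Phi$, and that a cover of $\Phi'$ lifts to a cover of $\Phi$. Part (c) follows from \eqref{rho_formula}.
\end{proof}

\subsection{The moment map}

We use the following theorem of King \cite[\S 3 and Proposition 6.5]{king}. Let $(\phi_e)$ be a representation of a quiver on Hermitian spaces $W_x$, and let $\theta_x$ be rational numbers. Suppose that $\sum\theta_x\dim W_x=0$, and that every subrepresentation $W'$ has \emph{weight} $\sum\theta_x\dim W'_x\ge0$. Then, the closure of the orbit of $(\phi_e)$ under $\prod GL(W_x)$ contains a representation satisfying
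\begin{equation}\label{king_eq}
\sum_{e\text{ into }x}\phi_e\phi_e^*-\sum_{e\text{ out of }x}\phi_e^*\phi_e=\theta_x\id\quad\text{for all }x.
\end{equation}

Let $A=(A_1,\ldots,A_k)$ be a tuple of block matrices $V\to E$, with blocks $A_{pj\kappa}$. For positive rational numbers $\alpha,\beta$, let $\rho_{\alpha,\beta}(A)$ be the minimum of $\alpha\dim F+\beta\dim V/V'$ over the common covers of $A_1,\ldots,A_k$. Fix Hermitian metrics on all summands, and write
\begin{equation*}
X_p=\sum_{j,\kappa}A_{pj\kappa}A_{pj\kappa}^*,\qquad Y_j=\sum_{p,\kappa}A_{pj\kappa}^*A_{pj\kappa}.
\end{equation*}

\begin{lem}\label{scaling}
The closure of the orbit of $A$ under $\prod GL(E_p)\times\prod GL(V_j)$ contains a tuple with $X_p\le\alpha\id$ and $Y_j\le\beta\id$ for all $p,j$, and with $\sum_p\tr X_p=\sum_j\tr Y_j=\rho_{\alpha,\beta}(A)$.
\end{lem}

\begin{proof}
Write $\rho=\rho_{\alpha,\beta}(A)$. The covers $(E,V)$ and $(0,0)$ show that $\rho\le\alpha\dim E$ and $\rho\le\beta\dim V$. Regard $A$ as a quiver representation, with $\theta=\alpha$ at each $E_p$ and $\theta=-\beta$ at each $V_j$. Add a source $V_0=\bC$ with $\theta=\rho-\alpha\dim E$, and arrows spanning $\operatorname{Hom}(V_0,E_p)$ for each $p\in[n]$. Add a sink $E_0=\bC$ with $\theta=\beta\dim V-\rho$, and arrows spanning $\operatorname{Hom}(V_j,E_0)$ for each $j\in[m]$. The total weight is zero.

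A subrepresentation determines a common cover $(F,V')$. If it contains $V_0$, then $F=E$, and if $V'\ne0$, then it contains $E_0$. When $V'=0$, its weight is therefore non-negative. When $V'\neq0$, its weight is $\beta\dim V/V'$ if it contains $V_0$, and $\alpha\dim F+\beta\dim V/V'-\rho$ if it does not. Both are non-negative, so King's theorem applies.

Equation \eqref{king_eq} at $E_p$ and $V_j$ gives the two inequalities. At $V_0$, it says that the arrows leaving $V_0$ have total squared norm $\alpha\dim E-\rho$. Summing the traces of \eqref{king_eq} over $E_1,\ldots,E_n$ now gives $\sum\tr X_p=\rho$.
\end{proof}

\subsection{Polynomial matrices}

The following is a standard property of minimal bases \cite{forney}.

\begin{lem}\label{minimal_basis}
Let $M(z)$ be a matrix with $b$ columns whose entries are polynomials of degree at most $R$. Then, the kernel of $M$ over $\bC(z)$ has a basis of polynomial vectors $y_1,\ldots,y_q$ with $\sum\deg y_l\le Rb$, which satisfies the following. If $c(\zeta)$ is the codimension of the span of the $y_l(\zeta)$ in $\ker M(\zeta)$, then $\sum_{\zeta\in\bC}c(\zeta)\le Rb$.
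\end{lem}

\begin{proof}
Regard $M$ as a map $\cO^b\to\cO(R)^{b'}$ on $\bP^1$. Its image is a vector bundle of degree at most $Rb$. Its kernel is therefore a subbundle $\bigoplus\cO(-e_l)$ with $\sum e_l\le Rb$. The summands give vectors $y_l$ of degree at most $e_l$ which are independent at every point. Thus, $c(\zeta)$ is the drop in the rank of $M$ at $\zeta$. A fixed non-zero minor of maximal size has degree at most $Rb$, and vanishes to order at least $c(\zeta)$ at every $\zeta$.
\end{proof}

\section{The Cadambe-Jafar scheme}\label{sec:cj}

We recall the construction of \cite{cj}, in a form that gives the diversity requirement of \cite{ot}.

\begin{prop}\label{lower_bound}
If $L\ge3\cdot4^{K(K-1)}$, then $\DoF(K,L)\ge K/6$. In particular, we have $\sup_K\DoF(K,L)\ge c\sqrt{\log L}$ for an absolute constant $c>0$.
\end{prop}

\begin{proof}
Put $e=K(K-1)$ and $D=\binom{2e}{e}\le4^e$, and suppose first that $L=3D$. Let every transmitter use, as its precoding vectors, the $D$ monomials of degree at most $e$ in the $e$ vectors $H_{ij}$ with $i\ne j$. At receiver $i$, the unwanted streams arrive as monomials of degree at most $e+1$ in the same vectors. There are $\binom{2e+1}{e}\le2D$ of these. The wanted streams arrive as $D$ further monomials, all involving $H_{ii}$. Any $3D$ distinct monomials are linearly independent when evaluated at $3D$ generic points, so the filters exist. This gives $KD$ streams.

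For $L\ge3D$, use this scheme on $\lfloor L/3D\rfloor\ge L/6D$ disjoint sets of slots. The last claim follows, using $\DoF(1,L)=1$ for small $L$.
\end{proof}

\section{Ranks of Hadamard products}\label{sec:mergers}

We saw in Example \ref{scalar_example} that no single Hadamard multiplier detects the rank of every block matrix. In this section, we show that a polylogarithmic number of multipliers suffice. We write $\avg_\nu$ for the average over a finite index set.

\begin{thm}\label{hadamard}
For every $N\ge2$, there exist an integer $R=O((\log N)^{3101})$ and matrices $a^1,\ldots,a^R\in\bC^{N\times N}$ such that every $N\times N$ block matrix $\Phi$ satisfies
\begin{equation*}
\avg_\nu\rk(a^\nu\circ\Phi)\ge\frac9{10}\rho_{1/R}(\Phi).
\end{equation*}
\end{thm}

Throughout this section, $n$ is a large integer and $Q=\lceil20\log n\rceil$. We assume that $n\ge n_0$, where $n_0$ is an absolute constant chosen so that $Q\ge340$ and $Q^{886}\le n$ for all $n\ge n_0$.

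\begin{defn}
An \emph{$(m,R,\lambda)$-merger} is a list $a^1,\ldots,a^R\in\bC^{n\times m}$ such that every $n\times m$ block matrix $\Phi$ satisfies
\begin{equation*}
\avg_\nu\rk(a^\nu\circ\Phi)\ge\left(1-\frac2Q\right)\rho_\lambda(\Phi).
\end{equation*}
We say that it has $m$ \emph{inputs} and $R$ \emph{seeds}.
\end{defn}

A second moment argument gives mergers with slightly more seeds than inputs. We then describe a construction which turns a chain of mergers into a new merger with many more inputs. One application gives a merger with as many inputs as seeds. Such a merger can be chained with itself, and a second application gives Theorem \ref{hadamard}.

\subsection{Random multipliers}

\begin{lem}\label{sampling}
Let $m,k\le n$ and $R=Q^3mk^3$. There exist $c^\nu_\kappa\in\bC^{n\times m}$, for $\nu\in[R]$ and $\kappa\in[k]$, such that
\begin{equation*}
\avg_\nu\rk\Big(\sum_\kappa c^\nu_\kappa\circ A_\kappa\Big)\ge\frac{\rho_{\alpha,\beta}(A)}{(1+1/Q)(\alpha+\beta)}
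\end{equation*}
for all $k$-tuples $A$ of $n\times m$ block matrices and all positive rational $\alpha,\beta$.
\end{lem}

\begin{proof}
Consider the compact torus of arrays $c=(c_{pj\kappa})$ with entries of absolute value 1. For $p,q\in[n]$, let $\Xi_{pq}$ be the set of characters $c_{pj\kappa}\overline{c_{qj\kappa'}}$, where $j\in[m]$ and $\kappa,\kappa'\in[k]$. Those with $p=q$ and $\kappa=\kappa'$ are trivial. For fixed $p,q$, the others are non-trivial and pairwise distinct. We have $|\Xi_{pq}|\le mk^2$.

Let the $k$-th roots of unity act on the torus by $c_{pj\kappa}\mapsto\omega^\kappa c_{pj\kappa}$. Choose $Q^3mk^2$ independent uniform points, and let $c^1,\ldots,c^R$ be the list of the points in their orbits. For each orbit, form the Gram matrix of $\Xi_{pq}$ with respect to the uniform probability measure on that orbit. These random matrices are independent and positive semi-definite, with mean $\id$ and eigenvalues at most $mk^2$.

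The matrix Chernoff bound \cite[Theorem 1.1]{tropp} implies that the average of $M$ independent positive semi-definite $b\times b$ matrices, with mean $\id$ and eigenvalues at most $B$, has an eigenvalue above $1+\epsilon$ with probability at most $b\exp(-\epsilon^2M/3B)$, for $0<\epsilon\le1$. Take $\epsilon=1/Q$ and sum over $p,q$. The total is at most $n^5e^{-Q/3}<1$. We may therefore fix our list so that
\begin{equation}\label{bessel}
\avg_\nu\Big\|\sum_{\chi\in\Xi_{pq}}\chi(c^\nu)G_\chi\Big\|^2\le\left(1+\frac1Q\right)\sum_{\chi\in\Xi_{pq}}\|G_\chi\|^2
\end{equation}
for all $p,q$ and all matrices $G_\chi$ of a common size.

Now, let $A,\alpha,\beta$ be given, and put $\rho=\rho_{\alpha,\beta}(A)$. The ranks in question are constant on the orbit of $A$, and can only drop on its closure. We may thus replace $A$ by the tuple given by Lemma \ref{scaling}. Write $A^\nu=\sum_\kappa c_\kappa^\nu\circ A_\kappa$ and $G^\nu=A^\nu(A^\nu)^*$. The $(p,q)$ block of $G^\nu$ is
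\begin{equation*}
\sum_{j,\kappa,\kappa'}c^\nu_{pj\kappa}\overline{c^\nu_{qj\kappa'}}\,A_{pj\kappa}A_{qj\kappa'}^*.
\end{equation*}
Averaging over the roots of unity kills the terms with $\kappa\ne\kappa'$, so $\avg_\nu\tr G^\nu=\sum\tr X_p=\rho$. When $p=q$, the coefficient of the trivial character is $X_p$. By \eqref{bessel}, we have
\begin{align*}
\avg_\nu\|G^\nu\|^2&\le\left(1+\frac1Q\right)\Big(\sum_p\|X_p\|^2+\sum_{p,q,j,\kappa,\kappa'}\|A_{pj\kappa}A_{qj\kappa'}^*\|^2\Big)\\
&=\left(1+\frac1Q\right)\Big(\sum_p\|X_p\|^2+\sum_j\|Y_j\|^2\Big)\le\left(1+\frac1Q\right)(\alpha+\beta)\rho.
\end{align*}
Finally, $\tr G^\nu\le(\rk A^\nu)^{1/2}\|G^\nu\|$, so Cauchy-Schwarz gives $\rho^2\le\avg_\nu\rk A^\nu\cdot\avg_\nu\|G^\nu\|^2$.
\end{proof}

Taking $k=1$, $\alpha=1/Q$, and $\beta=1$, we obtain:

\begin{cor}\label{basic_merger}
For every $m\le n$, there exists an $(m,Q^3m,1/Q)$-merger.
\end{cor}

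\subsection{Chains}\label{sec:chains}

\begin{defn}
A \emph{chain} consists of positive integers $k_1\le\cdots\le k_t$ with $t\le Q/20$, a number $\lambda$ whose reciprocal is a positive integer, and a $(k_i,k_{i+1},\lambda)$-merger $(a_i^\nu)_{\nu\in[k_{i+1}]}$ for each $1\le i<t$. We write $b_i=k_1\cdots k_i$, with $b_0=1$.
\end{defn}

Fix a chain. For $0\le i<t$, $\nu\in[k_{i+1}]$, and $\kappa\in[k_1]\times\cdots\times[k_i]$, define $f_\kappa^\nu\in\bC^n$ by
\begin{equation*}
f^\nu_\kappa(p)=a_1^{\kappa_2}(p,\kappa_1)\,a_2^{\kappa_3}(p,\kappa_2)\cdots a_i^{\nu}(p,\kappa_i).
\end{equation*}
When $i=0$, this is the empty product 1. The seed of each merger is the input index of the next, so only the last seed remains free. The next lemma shows that these vectors act as a merger with $b_i$ inputs, provided that all of the inputs are equal.

\begin{lem}\label{equal_inputs}
Let $W\subset E=\bigoplus_{p\in[n]}E_p$ be any subspace. For $0\le i<t$, we have
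\begin{equation*}
\avg_{\nu\in[k_{i+1}]}\dim\sum_\kappa f^\nu_\kappa W\ge\left(1-\frac2Q\right)^i\min_F\big(\lambda\dim F+b_i\rk(W\to E/F)\big),
\end{equation*}
where $F$ ranges over the graded subspaces of $E$.
\end{lem}

\begin{proof}
For $i=0$, take $F=0$. Suppose that $i>0$. For $j\in[k_i]$, let $W_j=\sum_{\kappa'}f^j_{\kappa'}W$ be the space obtained at level $i-1$ with seed $j$, and let $\Phi:\bigoplus W_j\to E$ be the sum of the inclusions. Then, $\sum_\kappa f_\kappa^\nu W$ is the image of $a_i^\nu\circ\Phi$.

For any graded $F$, the inductive hypothesis for the image of $W$ in $E/F$ gives
\begin{equation*}
\sum_j\rk(W_j\to E/F)\ge k_i\left(1-\frac2Q\right)^{i-1}\min_{F'\supset F}\big(\lambda\dim F'/F+b_{i-1}\rk(W\to E/F')\big).
\end{equation*}
Adding $\lambda\dim F$ and using \eqref{rho_formula}, we find that
\begin{equation*}
\rho_\lambda(\Phi)\ge\left(1-\frac2Q\right)^{i-1}\min_{F'}\big(\lambda\dim F'+b_i\rk(W\to E/F')\big).
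\end{equation*}
The claim follows because $(a_i^\nu)$ is a merger.
\end{proof}

To pass to unequal inputs, we apply Lemma \ref{equal_inputs} to the column space and to the row space of the same matrix.

\begin{lem}\label{weak}
Let $m\le\min(n,b_t)$. There exists a set $\cA\subset\bC^{n\times m}$ of at most $tk_t$ matrices such that every $n\times m$ block matrix $\Phi$ satisfies
\begin{equation*}
\max_{a\in\cA}\rk(a\circ\Phi)\ge\frac{\lambda}{2Qk_t}\rho_1(\Phi).
\end{equation*}
\end{lem}

\begin{proof}
Let $\cA$ consist of the matrices
\begin{equation*}
a^{i,\nu}(p,j)=\sum_{\kappa\in[k_1]\times\cdots\times[k_i]}f^\nu_\kappa(p)f^\nu_\kappa(j),\qquad0\le i<t,\quad\nu\in[k_{i+1}].
\end{equation*}
For $i=0$, this is the matrix of ones. Let $\Phi$ be given, and assume that $\rho=\rho_1(\Phi)$ is positive.

We first pass to a minor whose rank is robust. Call a minor \emph{large} if it is obtained either by dividing the target by a graded subspace of dimension at most $\rho/Q$, or by restricting to a graded subspace of codimension at most $\rho/Q$ in the source. Starting from $\Phi$, and keeping $\rho$ fixed, repeatedly replace the current matrix by a large minor with less than $7/8$ of its rank, for as long as one exists. After $u\le Q/2$ steps, the current matrix has $\rho_1\ge\rho/2$, and its rank $r$ satisfies
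\begin{equation}\label{rank_window}
\frac{\rho}{2m}\le r\le\left(\frac78\right)^u\rho,
\end{equation}
by Lemma \ref{basic}. Because $(8/7)^{\lfloor Q/2\rfloor}>2n$, the process stops in fewer than $\lfloor Q/2\rfloor$ steps. We obtain a minor $\Phi':V'\to E'$ of rank $r$ satisfying \eqref{rank_window}, all of whose large minors have rank at least $7r/8$.

Put $x=\lambda\rho/(Qr)$. If $x<1$, then $\rk\Phi\ge r>\lambda\rho/Q$, and the matrix of ones suffices. Otherwise, let $i$ be the largest index with $b_i\le x$. By \eqref{rank_window}, we have $x<m\le b_t$. Hence, $i<t$ and $b_i>x/k_t$.

Let $W\subset E'$ be the image of $\Phi'$. A graded $F\subset E'$ either has $\lambda\dim F\ge\lambda\rho/Q\ge b_ir$, or has $\rk(W\to E'/F)\ge7r/8$. As $(1-2/Q)^i\ge9/10$, Lemma \ref{equal_inputs} gives
\begin{equation*}
\avg_\nu\dim\sum_\kappa f^\nu_\kappa W\ge\frac9{10}\cdot\frac78\,b_ir\ge\frac34\,b_ir.
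\end{equation*}
The same bound holds for the image of the transpose of $\Phi'$ in $(V')^*$, which is graded by $[m]\subset[n]$.

Now, $a^{i,\nu}\circ\Phi'=\sum_\kappa f^\nu_\kappa\Phi'f^\nu_\kappa$ is the composition
\begin{equation*}
V'\to W^{\oplus b_i}\to E',\qquad v\mapsto(\Phi'f_\kappa^\nu v)_\kappa,\qquad(w_\kappa)\mapsto\sum_\kappa f^\nu_\kappa w_\kappa.
\end{equation*}
We have just shown that both maps have average rank at least $\frac34b_ir$, while the space in the middle has dimension $b_ir$. By Sylvester's rank inequality,
\begin{equation*}
\avg_\nu\rk(a^{i,\nu}\circ\Phi)\ge\frac12b_ir>\frac{xr}{2k_t}=\frac{\lambda\rho}{2Qk_t}.\qedhere
\end{equation*}
\end{proof}

Lemma \ref{weak} loses a large factor. We recover it by duplicating the inputs and taking random linear combinations.

\begin{prop}\label{bootstrap}
Given a chain, put $k=Q^3k_t/\lambda$. If $k^2\le n$ and $km\le\min(n,b_t)$, then there exists an $(m,k^7,1/k)$-merger.
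\end{prop}

\begin{proof}
Apply Lemma \ref{weak} with $km$ in place of $m$, and cut each member of $\cA$ into $k$ matrices of size $n\times m$. This gives at most $ktk_t\le k^2$ matrices, which we list as $g_1,\ldots,g_{k^2}$, adding zero matrices if necessary.

Let $\Phi:V\to E$ be an $n\times m$ block matrix, and let $\Phi'$ be its restriction to a graded subspace $V'$. The space $\sum_l(g_l\circ\Phi)(V')$ contains the image of $a\circ(\Phi')^{(k)}$ for every $a\in\cA$. By Lemmas \ref{weak} and \ref{basic}(c),
\begin{equation}\label{expansion}
\dim\sum_l(g_l\circ\Phi)(V')\ge\frac{\lambda k}{2Qk_t}\rho_{1/k}(\Phi')\ge Q\rho_{1/k}(\Phi').
\end{equation}

Let $A_l:E^*\to V^*$ be the transpose of $g_l\circ\Phi$. We regard it as an $n\times1$ block matrix, forgetting the grading on $E^*$ and padding $V^*$ with zero summands. The common covers of the $A_l$ are the pairs $((V')^\perp,B^\perp)$, where $V'\subset V$ is graded and $B\subset E$ is any subspace containing $\sum_l(g_l\circ\Phi)(V')$. By \eqref{expansion} and Lemma \ref{basic}(b), such a pair has
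\begin{equation*}
\dim V/V'+\frac1Q\dim B\ge\dim V/V'+\rho_{1/k}(\Phi')\ge\rho_{1/k}(\Phi).
\end{equation*}
That is, $\rho_{1,1/Q}(A)\ge\rho_{1/k}(\Phi)$.

Lemma \ref{sampling}, for $k^2$-tuples of $n\times1$ block matrices, gives vectors $c^\nu_l\in\bC^n$, for $\nu\in[Q^3k^6]$, which do not depend on $\Phi$. Define $a^\nu(p,j)=\sum_lc_l^\nu(j)g_l(p,j)$. The transpose of $a^\nu\circ\Phi$ is $\sum_lc^\nu_l\circ A_l$, so
\begin{equation*}
\avg_\nu\rk(a^\nu\circ\Phi)\ge\left(1+\frac1Q\right)^{-2}\rho_{1/k}(\Phi)\ge\left(1-\frac2Q\right)\rho_{1/k}(\Phi).
\end{equation*}
Repeating the list $k/Q^3$ times gives exactly $k^7$ seeds.
\end{proof}

\subsection{Two iterations}

\begin{proof}[Proof of Theorem \ref{hadamard}]
Take $n=\max(N^2,n_0)$. By Corollary \ref{basic_merger}, there is a chain with $t=17$, $k_i=Q^{3i}$, and $\lambda=1/Q$. It has $b_t=Q^{459}$ and $k=Q^{55}$. Proposition \ref{bootstrap}, with $m=Q^{385}$, gives a $(Q^{385},Q^{385},Q^{-55})$-merger.

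Copies of this merger form a chain with $t=\lfloor Q/20\rfloor$, all $k_i=Q^{385}$, and $\lambda=Q^{-55}$. Because $t\ge\log n-1$, it has $b_t\ge n$. It also has $k=Q^{443}\le\sqrt n$. Proposition \ref{bootstrap}, with $m=N\le\sqrt n$, gives an $(N,R,1/k)$-merger with $R=Q^{3101}$. Keep only the first $N$ rows of each of its matrices. As $1-2/Q\ge9/10$ and $\rho_{1/k}\ge\rho_{1/R}$, the theorem follows.
\end{proof}

\section{The degeneration}\label{sec:degen}

We now return to channels. A \emph{configuration} is a collection of subspaces $U_i,V_j\subset\bC^L$, for $i,j\in[K]$. Given a channel $H$, we define $Z_{ij}$ and $Z$ as in the introduction. As $H$ specializes, an upper bound on $\sum\rk Z_{ij}$ is preserved, but the non-degeneracy of $Z$ may be lost. We replace non-degeneracy by a closed condition.

\subsection{Balanced limits}

Let $P_W$ denote the Hermitian orthogonal projection onto $W\subset\bC^L$.

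\begin{defn}
A configuration is \emph{balanced} if $\sum_iP_{U_i}$ and $\sum_jP_{V_j}$ have the same diagonal.
\end{defn}

\begin{prop}\label{balanced}
Fix an integer $\tau$ and the dimensions of all of the $U_i$ and $V_j$. Suppose that a Zariski dense set of channels admit a configuration with these dimensions for which $Z$ is a perfect pairing and $\sum\rk Z_{ij}\le\tau$. Then, \emph{every} channel admits a balanced configuration with these dimensions for which $\sum\rk Z_{ij}\le\tau$.
\end{prop}

\begin{proof}
First, let $H$ be in the given set, and let $A_i,B_j$ be matrices whose columns are bases of $U_i,V_j$. For $t\in\bR^L$, consider the configuration $(e^{-t}U_i,e^tV_j)$. Because the $H_{ij}$ are diagonal, the matrix of $Z$ in the bases $e^{-t}A_i,e^tB_j$ does not depend on $t$. Put
\begin{equation*}
\varphi(t)=\frac12\sum_i\log\det(A_i^*e^{-2t}A_i)+\frac12\sum_j\log\det(B_j^*e^{2t}B_j).
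\end{equation*}
Passing to orthonormal bases multiplies the non-zero number $|\det Z|$ by $e^{-\varphi(t)}$, and the result is bounded in terms of $H$. Hence, $\varphi$ is bounded below.

A smooth function on $\bR^L$ which is bounded below has points at which its gradient is arbitrarily small. Here, the gradient is the diagonal of $\sum_jP_{e^tV_j}-\sum_iP_{e^{-t}U_i}$. By compactness of the Grassmannians, some limit of the rescaled configurations is balanced. The ranks of the $Z_{ij}$ do not increase in the limit.

Again by compactness, the set of channels satisfying the conclusion is closed in the Euclidean topology. We have shown that it contains a Zariski dense constructible set, which is dense in the Euclidean topology.
\end{proof}

\subsection{Restricting the slots}

For a finite set $S$ and a subset $T\subset S$, we regard $\bC^T$ both as a coordinate subspace and as a coordinate quotient of $\bC^S$. Put $h=1+\log L$.

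\begin{defn}
Subspaces $V_1,\ldots,V_K\subset\bC^S$ are \emph{$\Delta$-spread} if $\sum_j\rk(V_j\to\bC^T)\ge\Delta|T|$ for all $T\subset S$.
\end{defn}

\begin{ex}
$K$ copies of $\bC^S$ are $K$-spread. Any $K$ lines spanned by vectors with no zero coordinates are $K/|S|$-spread, even if the lines all coincide.
\end{ex}

\begin{lem}\label{spread_one}
Let $V_1,\ldots,V_K\subset\bC^{S_0}$ have total dimension $r>0$, where $|S_0|\le L$. Then, there exist a non-empty $S\subset S_0$ and a number $\Delta$ with $\Delta|S|\ge r/h$, such that the spaces $V_j\cap\bC^S$ are $\Delta$-spread in $\bC^S$.
\end{lem}

\begin{proof}
Write $g(S)=\sum_j\dim(V_j\cap\bC^S)$. Consider the upper boundary of the convex hull of the points $(|S|,g(S))$. Let its vertices lie over $0=x_0<x_1<\cdots<x_q=|S_0|$, and let $\Delta_l$ be its slope over $[x_{l-1},x_l]$. Then,
\begin{equation*}
r=\sum_l\Delta_l(x_l-x_{l-1})\le\max_l(\Delta_lx_l)\sum_l\frac{x_l-x_{l-1}}{x_l}\le h\max_l(\Delta_lx_l).
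\end{equation*}
Choose $l$ attaining the maximum, let $S$ be a set giving the $l$-th vertex, and put $\Delta=\Delta_l$. For $T\subset S$, concavity gives $g(S)-g(S\setminus T)\ge\Delta|T|$, which is the required inequality.
\end{proof}

\begin{prop}\label{spread_two}
Suppose that $H$ admits a balanced configuration with $\sum\dim V_j=r>0$ and $\sum\rk Z_{ij}\le\tau$. Then, for some non-empty $S\subset[L]$, the restriction of $H$ to the slots in $S$ admits a configuration with $\sum\rk Z_{ij}\le\tau$, in which the $V_j$ are $\frac{r}{hL}$-spread and the $U_i$ are $\frac{r}{h^2|S|}$-spread.
\end{prop}

\begin{proof}
Apply Lemma \ref{spread_one} to the $V_j$, obtaining a set $S_1$. For any $W\subset\bC^L$, we have
\begin{equation*}
\dim(W\cap\bC^{S_1})\le\tr(P_WP_{\bC^{S_1}})\le\rk(W\to\bC^{S_1}).
\end{equation*}
Because the configuration is balanced, it follows that
\begin{equation*}
\sum_i\rk(U_i\to\bC^{S_1})\ge\sum_j\dim(V_j\cap\bC^{S_1})\ge\frac rh.
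\end{equation*}
Replace each $V_j$ by its intersection with $\bC^{S_1}$, and each $U_i$ by its projection to $\bC^{S_1}$. This does not increase the rank of any $Z_{ij}$, and the new $V_j$ are $\frac r{hL}$-spread.

Now, apply Lemma \ref{spread_one} to the new $U_i$, obtaining $S\subset S_1$. Intersect the $U_i$ with $\bC^S$, and project the $V_j$ to $\bC^S$. Again, the ranks do not increase. The $U_i$ are now $\frac{r}{h^2|S|}$-spread, and projection preserves the spread of the $V_j$.
\end{proof}

\section{The special channel}\label{sec:special}

Let $R$ and $a^1,\ldots,a^R$ be given by Theorem \ref{hadamard} for $N=\max(K,L,2)$. For each $j\in[K]$, let $a_j(z)\in\bC[z]^L$ be the vector of polynomials of degree less than $R$ whose $p$-th coordinate takes the value $a^\nu(j,p)$ at $z=\nu$, for all $\nu\in[R]$. Fix distinct complex numbers $z_1,\ldots,z_K$.

\begin{defn}
The \emph{special channel} is given by $H^0_{ij}=a_j(z_i)\,a_i(z_j)\in\bC^L$.
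\end{defn}

In this section, we fix a non-empty set $S\subset[L]$ of cardinality $s$, and restrict $H^0$ and the $a_j$ to the slots in $S$.

\begin{defn}
Given subspaces $V_1,\ldots,V_K\subset\bC^S$ and an integer $d\ge1$, let $\cN_V(d)$ be the $\bC(z)$-vector space of all $y(w)\in\bC(z)[w]^S$, of degree less than $d$ in $w$, such that
\begin{equation*}
\langle y(z_j),a_j(z)v\rangle=0\quad\text{for all }j\in[K]\text{ and }v\in V_j.
\end{equation*}
\end{defn}

\begin{lem}\label{small_kernel}
If the $V_j$ are $2Rd$-spread, then $\dim\cN_V(d)\le ds/10$.
\end{lem}

\begin{proof}
Let $E_p=\bC^d$ for $p\in S$, and write $\gamma_j=(1,z_j,\ldots,z_j^{d-1})$. Define $\Phi:V=\bigoplus V_j\to E=\bigoplus E_p$ by $\Phi_{pj}(v)=v_p\gamma_j$. Let $\Phi(z)$ be obtained by multiplying $\Phi_{pj}$ by the $p$-th coordinate of $a_j(z)$. Then, $\cN_V(d)$ is the kernel of the transpose of $\Phi(z)$. At $z=\nu$, this transpose is $a^\nu\circ\Phi^T$, where we pad with zero summands. By Theorem \ref{hadamard}, it therefore suffices to prove that $\rho_{1/R}(\Phi^T)\ge\dim E=ds$.

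The covers of $\Phi^T$ are the pairs $((V')^\perp,F^\perp)$, where $(F,V')$ is a cover of $\Phi$. We thus need to show that every cover of $\Phi$ has $\dim V/V'\ge R\dim E/F$.

Let $T$ be the set of $p\in S$ with $F_p\ne E_p$, and let $T_j$ be the set of $p\in T$ with $\gamma_j\in F_p$. Any $d$ of the $\gamma_j$ are linearly independent, so $\sum_j|T_j|\le d|T|$. The map $V_j\to E/F$ has the same kernel as the projection $V_j\to\bC^{T\setminus T_j}$. Therefore,
\begin{equation*}
\dim V/V'\ge\sum_j\big(\rk(V_j\to\bC^T)-|T_j|\big)\ge(2R-1)d|T|\ge R\dim E/F.\qedhere
\end{equation*}
\end{proof}

We will apply Lemma \ref{small_kernel} once to the $V_j$ and once to the $U_i$.

\begin{prop}\label{special_bound}
Let $d\ge R$ and $d'\ge20Rd$ be integers. Suppose that the $V_j\subset\bC^S$ are $8Rd$-spread and that the $U_i\subset\bC^S$ are $2Rd'$-spread. Then, for the special channel,
\begin{equation*}
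\sum_{i,j}\rk Z_{ij}\ge\frac12dd's.
\end{equation*}
\end{prop}

\begin{proof}
Write $\tau_i=\sum_j\rk Z_{ij}$ and $\tau=\sum_i\tau_i$. The space $\cN_V(2d)$ is the kernel of a matrix $M(z)$ with $2ds$ columns and entries of degree less than $R$. Let $y_1(z,w),\ldots,y_q(z,w)$ be the basis given by Lemma \ref{minimal_basis}. Let $e_l$ be the degree of $y_l$ in $z$, and let $c_i$ be the codimension of the span of the $y_l(z_i,w)$ in $\ker M(z_i)$. We have
\begin{equation}\label{degree_bounds}
\sum_le_l\le2Rds,\qquad\sum_ic_i\le2Rds.
\end{equation}

Re-order so that $y_1,\ldots,y_\theta$ is a basis of the span of all of the $y_l$ in $\bC(z,w)^S$. The vectors $w^by_l$ with $0\le b<2d$ and $l\le\theta$ are linearly independent over $\bC(z)$, and lie in $\cN_V(4d)$. Lemma \ref{small_kernel} gives $2d\theta\le4ds/10$, that is,
\begin{equation}\label{theta_bound}
\theta\le s/5.
\end{equation}

We next relate the $U_i$ to the $y_l$. Let $u(w)$ be a polynomial of degree less than $d$ with coefficients in $U_i$. The requirement that $\langle u(z_j),H^0_{ij}v\rangle=0$ for all $j$ and all $v\in V_j$ imposes at most $\tau_i$ linear conditions on $u$. The polynomial $a_i(w)u(w)$ has degree less than $2d$, and by the definition of $H^0$, the requirement says exactly that it lies in $\ker M(z_i)$. After imposing at most $c_i$ further conditions, it lies in the $\bC$-span of the $y_l(z_i,w)$. We obtain in this way a $\bC$-vector space $\cP_i$ of polynomials $u(w)$, with
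\begin{equation*}
\dim\cP_i\ge d\dim U_i-\tau_i-c_i.
\end{equation*}

Let $U_i'\subset U_i\otimes\bC(w)$ be the $\bC(w)$-span of $\cP_i$. The projection onto some set of $\dim U'_i$ coordinates is injective on $U'_i$, so $\dim_\bC\cP_i\le d\dim_{\bC(w)}U'_i$. Hence, $U_i'$ has codimension at most $(\tau_i+c_i)/d$ in $U_i\otimes\bC(w)$. Moreover, $a_i(w)U_i'$ is contained in the $\bC(w)$-span of the $y_l(z_i,w)$.

Now, consider the $\bC(w)$-vector space of all $x(z)\in\bC(w)[z]^S$ of degree less than $d'$ in $z$. It has dimension $d's$. Require first that $\langle x,y_l\rangle=0$ for $l\le\theta$. This imposes at most $\theta d'+\sum e_l$ conditions, and implies the same identity for all $l\le q$. Setting $z=z_i$, we find that
\begin{equation}\label{dual_condition}
\langle x(z_i),a_i(w)u\rangle=0
\end{equation}
for all $i$ and all $u\in U_i'$. At most $\sum_i(\tau_i+c_i)/d$ further conditions ensure that \eqref{dual_condition} holds for all $i$ and all $u\in U_i$. The resulting $x$ lie in the space $\cN_U(d')$, with the names of the variables $z$ and $w$ exchanged. By Lemma \ref{small_kernel}, \eqref{degree_bounds}, and \eqref{theta_bound}, we conclude that
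\begin{equation*}
\frac{d's}{10}\ge d's-\frac{d's}5-2Rds-\frac{\tau+2Rds}{d}.
\end{equation*}
Therefore, $\tau/d\ge\frac7{10}d's-4Rds\ge\frac12d's$.
\end{proof}

\section{The rank inequality and degrees of freedom}\label{sec:proof}

We keep the notation $h=1+\log L$, and the integer $R$ of \S\ref{sec:special}. For $L\ge2$, we have $R^3h^4=O((\log KL)^{9307})$.

\begin{thm}\label{rank_inequality}
There is a non-empty Zariski open set of channels for which every configuration satisfies
\begin{equation*}
(\rk Z)^2\le1280R^3h^4\cdot L\cdot\sum_{i,j}\rk Z_{ij}.
\end{equation*}
\end{thm}

\begin{proof}
Suppose instead that a Zariski dense set of channels admit a configuration violating the inequality. Given such a configuration, choose bases of the $U_i$ and $V_j$, and keep only the basis vectors indexing an invertible submatrix of $Z$ of maximal size. The inequality is still violated, and $Z$ is now a perfect pairing.

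There are finitely many possibilities for the dimensions of the subspaces and for $\tau=\sum\rk Z_{ij}$, so we may assume that these are constant on a Zariski dense set of channels. Write $r=\rk Z=\sum\dim V_j$. We have $r\le\tau$ and
\begin{equation}\label{violation}
r^2>1280R^3h^4L\tau.
\end{equation}
In particular, $\Delta=r/(h^2L)$ satisfies $\Delta\ge80R^3$.

Apply Proposition \ref{balanced} to the special channel, and then apply Proposition \ref{spread_two}. We obtain a set $S$ of cardinality $s\ge1$, and a configuration in $\bC^S$ with $\sum\rk Z_{ij}\le\tau$. Its $V_j$ are $\Delta$-spread, and its $U_i$ are $\Delta'$-spread, where $\Delta'=r/(h^2s)\ge\Delta$. Put
\begin{equation*}
d=\left\lfloor\frac{\Delta}{80R^2}\right\rfloor\ge\frac{\Delta}{160R^2},\qquad d'=\left\lfloor\frac{\Delta'}{2R}\right\rfloor\ge\frac{\Delta'}{4R}.
\end{equation*}
Then, $d\ge R$, $d'\ge20Rd$, $8Rd\le\Delta$, and $2Rd'\le\Delta'$. Proposition \ref{special_bound} gives
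\begin{equation*}
\tau\ge\frac12dd's\ge\frac{\Delta\Delta's}{1280R^3}=\frac{r^2}{1280R^3h^4L},
\end{equation*}
contradicting \eqref{violation}.
\end{proof}

\begin{ex}
Take $U_i=V_j=\bC^L$ for all $i,j$. For generic $H$, we have $\rk Z=KL$ and $\sum\rk Z_{ij}=K^2L$, so $(\rk Z)^2=L\sum\rk Z_{ij}$. Theorem \ref{rank_inequality} is therefore sharp up to its polylogarithmic factor.
\end{ex}

\begin{cor}\label{upper_bound}
For all $K\ge1$ and $L\ge2$, we have $\DoF_X(K,L)=O((\log L)^{9307})$, with an absolute implied constant.
\end{cor}

\begin{proof}
Given a scheme with $D$ streams, let $U_i$ be the span of the $u_\sigma$ with $i(\sigma)=i$, and let $V_j$ be the span of the $v_\sigma$ with $j(\sigma)=j$. By \eqref{scheme_eq}, we have $\rk Z=D$, and $\rk Z_{ij}$ is the number of streams from $j$ to $i$. Thus, $\sum\rk Z_{ij}=D$ as well. Theorem \ref{rank_inequality} gives
\begin{equation*}
\DoF_X(K,L)\le C_0(\log KL)^{9307}
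\end{equation*}
for an absolute constant $C_0$.

It remains to remove the dependence on $K$. Let $d=\lfloor\DoF_X(K,L)\rfloor\ge1$. We may discard all but $dL$ of the streams, and those that remain involve at most $dL$ transmitters and at most $dL$ receivers. There are finitely many choices for these, so one choice works for a Zariski dense set of channels. It follows that $\DoF_X(dL,L)\ge d$, and so
\begin{equation*}
d\le C_0(\log d+2\log L)^{9307}.
\end{equation*}
If $d\le L$, then $d\le C_0(3\log L)^{9307}$. If $d>L$, then $d\le C_0(3\log d)^{9307}$, so $d$ is bounded by an absolute constant.
\end{proof}

Together with Proposition \ref{lower_bound}, this proves Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{bdwy} B. Barak, Z. Dvir, A. Wigderson, and A. Yehudayoff, \emph{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proc. STOC 2011; arXiv:1009.4375.

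\bibitem{bt} G. Bresler and D. Tse, \emph{3 user interference channel: degrees of freedom as a function of channel diversity}, Proc. 47th Allerton Conference, 2009.

\bibitem{cj} V. R. Cadambe and S. A. Jafar, \emph{Interference alignment and degrees of freedom of the $K$-user interference channel}, IEEE Trans. Inform. Theory \textbf{54} (2008); arXiv:0707.0323.

\bibitem{cjw} V. R. Cadambe, S. A. Jafar, and C. Wang, \emph{Interference alignment with asymmetric complex signaling -- settling the H{\o}st-Madsen-Nosratinia conjecture}, IEEE Trans. Inform. Theory \textbf{56} (2010); arXiv:0904.0274.

\bibitem{dgos} Z. Dvir, A. Garg, R. Oliveira, and J. Solymosi, \emph{Rank bounds for design matrices with block entries and geometric applications}, Discrete Analysis (2018); arXiv:1610.08923.

\bibitem{dw} Z. Dvir and A. Wigderson, \emph{Kakeya sets, new mergers, and old extractors}, SIAM J. Comput. \textbf{40} (2011).

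\bibitem{forney} G. D. Forney, Jr., \emph{Minimal bases of rational vector spaces, with applications to multivariable linear systems}, SIAM J. Control \textbf{13} (1975).

\bibitem{gk} V. Guruswami and S. Kopparty, \emph{Explicit subspace designs}, Combinatorica \textbf{36} (2016).

\bibitem{js} S. A. Jafar and S. Shamai, \emph{Degrees of freedom region of the MIMO X channel}, IEEE Trans. Inform. Theory \textbf{54} (2008).

\bibitem{kn} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem{king} A. D. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994).

\bibitem{lo} C. T. Li and A. \"Ozg\"ur, \emph{Channel diversity needed for vector space interference alignment}, IEEE Trans. Inform. Theory \textbf{62} (2016); arXiv:1402.5326.

\bibitem{nz} N. Nisan and D. Zuckerman, \emph{Randomness is linear in space}, J. Comput. System Sci. \textbf{52} (1996).

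\bibitem{ot} A. \"Ozg\"ur and D. Tse, \emph{Achieving linear scaling with interference alignment}, Proc. IEEE ISIT 2009.

\bibitem{sl} R. Sun and Z.-Q. Luo, \emph{Interference alignment using finite and dependent channel extensions: the single beam case}, IEEE Trans. Inform. Theory \textbf{61} (2015); arXiv:1307.6125.

\bibitem{ts} A. Ta-Shma, \emph{On extracting randomness from weak random sources}, Proc. STOC 1996.

\bibitem{tropp} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012).

\end{thebibliography}

\end{document}
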